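\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Counting space curves over an arbitrary field]
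{Counting rational and elliptic space curves over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
First, we show that the rational curves, and also the elliptic curves, of degree $d$ through $2d$ points of $\PP^3$ have a count with values in the Grothendieck--Witt ring of the ground field, and that this count depends only on the fields of definition of the points. The ground field is arbitrary. Such invariants were known for rational curves on del Pezzo surfaces in characteristic different from two and three. The proof is an algebraic form of Cho's argument for real $J$-holomorphic discs in dimension six.
Then, we determine the count of rational curves over every field of characteristic different from two. It is an integral combination of standard Witt invariants, whose coefficients are given by the Welschinger numbers of $\PP^3$.
\end{abstract}
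\maketitle

\section{Introduction}
Let $k$ be a field. We denote by $GW(k)$ and $W(k)$ the Grothendieck--Witt ring and the Witt ring of non-degenerate symmetric bilinear forms over $k$, and by $\la a\ra$ the form $(x,y)\mapsto axy$. An element of $GW(k)$ is determined by its rank and its image in $W(k)$. Throughout the paper we fix
$$g\in\{0,1\},\qquad d\geq g+3,\qquad n=2d.$$
A \emph{configuration} over $k$ is a point $\bx\in\PP^3(A)$, where $A$ is an \'etale $k$-algebra of degree $n$, called the \emph{type} of $\bx$. For $k=\RR$, the type records the number of pairs of conjugate points.

Finitely many curves of genus $g$ and degree $d$ pass through a general configuration. Their fields of definition vary with $\bx$, and the problem is to count them so that the result does not. In the following statement, $\theta(f)$ is an explicit determinant in the coefficients of a map $f:\PP^1\to\PP^3$ (see (\ref{eq:theta})). The classes $\beta_0(A),\dots,\beta_d(A)\in W(k)$ are the basic Witt invariants of \cite{BRW}, recalled in section \ref{sec:conj}. For example, $\beta_0=1$ and $\beta_1(A)$ is the trace form of $A$.

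\medskip
{\bf Theorem}
{\it There is an open set $U\subset(\PP^3_\ZZ)^n$, whose complement has codimension at least two in every characteristic, with the following property. For a configuration $\bx$ in $U$ over any field $k$, the curves of genus $g$ and degree $d$ through $\bx$ have a count $N_{g,d}(\bx)\in GW(k)$, which is a sum of local contributions and whose rank is the number of complex curves. Moreover,
\begin{enumerate}
\item $N_{g,d}(\bx)$ depends only on the type $A$ of $\bx$, and it is hyperbolic if $d+g$ is even.
\item If $g=0$, $d$ is odd and the scheme of curves through $\bx$ is \'etale, then
$$N_{0,d}(\bx)=\sum_f \Tr_{k(f)/k}\la\theta(f)\ra.$$
Over $\RR$, the sign of $\theta(f)$ is Welschinger's spinor state, up to a sign which depends only on $d$.
\item Let $w_{g,d}(s)$ be the signature of the count for $A=\CC^s\times\RR^{n-2s}$. There are unique integers $b_j$ with $w_{g,d}(s)=\sum_j b_j2^j\binom{d-s}{j}$ for $0\leq s\leq d$. If $g=0$ and $\operatorname{char}k\neq2$, then
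$$N_{g,d}(\bx)=\sum_{j=0}^d b_j\beta_j(A)\quad\text{in } W(k).$$
If $g=1$ and $\operatorname{char}k\neq 2$, this holds up to a multiple of the $2$-torsion class $\la2\ra-1$. It holds exactly if $k$ is finite, or $2$ is a square in $k$, or $A=k^n$.
\end{enumerate}}
\medskip

For $k=\RR$, invariant signed counts of rational space curves were found by Welschinger \cite{W} and computed by Brugall\'e and Georgieva \cite{BG}. Real counts in genus one were defined by Georgieva and Zinger \cite{GZ}. Over more general fields, Levine \cite{Le} and Kass, Levine, Solomon and Wickelgren \cite{KLSW} defined counts of rational curves on del Pezzo surfaces, in characteristic different from two and three. Brugall\'e, Rau and Wickelgren \cite{BRW} discovered the formula of (3) for those counts, and proved it for rational del Pezzo surfaces of degree at least six. To our knowledge, the existence of such counts was open for $\PP^3$, in genus zero as well as in genus one.

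To define a degree in $GW(k)$ for the evaluation map from a moduli space of stable maps, one needs a square root of its relative canonical bundle. Some of the divisors of reducible curves obstruct this square root. Cho \cite{C} met the same difficulty for $J$-holomorphic discs (see also Solomon \cite{So}). He matched the boundary strata in pairs by conjugating one disc component. The signs of a pair do not always cancel. But in dimension six, he showed that they do cancel whenever the image of the stratum under the evaluation map has codimension one, and that the other strata do not affect the degree.

We follow this plan over $\Spec\ZZ$. Cancellation of signs is replaced by divisibility by two in a Picard group, and Cho's dimension count shows that the divisors where divisibility fails are contracted. In genus one we must also control limits which contract the elliptic component. What remains is a finite flat map onto $U$, and duality for this map gives a bilinear form on a vector bundle over $U$. Two configurations of the same type are joined by affine lines inside $U$, and this proves the invariance.

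The construction of \cite{KLSW} is based on the nodes of a curve on a surface, and it needs a study of cusps and tacnodes. A general space curve has no nodes, and we never classify singular images. For this reason no characteristic has to be excluded. This is useful even over $\QQ$. In section \ref{sec:conj}, good reduction at the odd primes gives (3) up to $2$-torsion. In section \ref{sec:two}, we remove the torsion for rational curves by letting points collide in characteristic two. The last section compares $\theta$ with the spinor state and gives examples.

Our square root uses the assumption $g\leq1$, and we make no claim in higher genus. In genus one we do not know whether the torsion term vanishes, and we do not compute the numbers $w_{1,d}(s)$. We expect them to agree up to sign with the counts of \cite{GZ}, but we do not prove this.

\section{Orientation of the moduli space of space curves}\label{sec:or}
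\subsection{A square root of the relative canonical bundle}
Let $P=(\PP^3_\ZZ)^n$. Let $\CK$ be the stack over $\ZZ$ of stable maps $(C,p_1,\dots,p_n,f)$ to $\PP^3$ of genus $g$ and degree $d$, and let $ev:\CK\to P$ be the evaluation map. We write $\pi$ for the projection of the universal curve, $H=f^*\CO(1)$, and $D=p_1+\dots+p_n$.

\begin{definition}
A stable map is \emph{admissible} if $C$ has at most one node, and each irreducible component has positive degree $e$ and carries exactly $2e$ marked points.
\end{definition}

The admissible maps form an open substack $\CM\subset\CK$. It is smooth over $\ZZ$ of relative dimension $3n$, and the forgetful map $\CM\to\overline{\CM}_{g,n}$ is smooth (see section \ref{sec:mod} for these facts). The group $S_n\times GL_4$ acts on $\CM$. We denote by $\sigma$ the sign character of $S_n$ and by $\chi$ the determinant character of $GL_4$, and regard them as equivariant line bundles. Let
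$$\omega_{ev}=\omega_{\CM/\ZZ}\otimes ev^*\omega_{P/\ZZ}^{-1}.$$

\begin{prop}\label{prop:or}
There is an equivariant line bundle $\Theta$ on $\CM$ with an equivariant isomorphism
\begin{equation}\label{eq:or}
\omega_{ev}\cong\Theta^{2}\otimes\chi^{d+g-1}.
\end{equation}
\end{prop}
\begin{proof}
We write the equivariant Picard group additively. Let $\lambda=\det\pi_*\omega_\pi$, $\psi_i=p_i^*\omega_\pi$ and $\psi=\sum\psi_i$, and let $\Delta$ be the divisor of nodal curves. We claim that
\begin{equation}\label{eq:can}
\omega_{\overline{\CM}_{g,n}/\ZZ}=13\lambda+\psi-2\Delta+\sigma.
\end{equation}
Over $\CC$ and without the group action, this is the usual formula for the canonical class (\cite{ACG}, Chapter XIII, \S7). The stack $\overline{\CM}_{g,n}$ is smooth and proper over $\ZZ$ with geometrically connected fibers. So the isomorphism exists over $\ZZ$ and is unique up to sign, and it is therefore equivariant up to a character of $S_n$. To find the character, take a general curve on which $p_1,p_2$ lie on a rational tail. The transposition $(12)$ fixes this point and acts on the tangent space as a reflection, while it acts trivially on the fibers of $\lambda$, $\psi$ and $2\Delta$. This proves (\ref{eq:can}).

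Let $T$ be the tangent bundle of $\PP^3$. The relative tangent bundle of $\CM\to\overline{\CM}_{g,n}$ is $\pi_*f^*T$, and $ev^*T_P=\pi_*(f^*T|_D)$. Hence
$$\omega_{ev}=\omega_{\overline{\CM}_{g,n}/\ZZ}-\det R\pi_*\big(f^*T(-D)\big).$$
The bundle $H(-D)$ has negative degree on every component, so $\mathcal F=R^1\pi_*H(-D)$ is a vector bundle of rank $d+g-1$. Also $R^1\pi_*\CO(-D)$ is dual to $\pi_*\omega_\pi(D)$, whose determinant is $\lambda+\sigma$ by the residue sequence. So the Euler sequence $0\to\CO\to H^{\oplus4}\to f^*T\to0$ gives
$$-\det R\pi_*\big(f^*T(-D)\big)=4\det\mathcal F+(d+g-1)\chi+\lambda+\sigma.$$
As $2\sigma=0$, we obtain
$$\omega_{ev}=2\,(7\lambda-\Delta+2\det\mathcal F)+\psi+(d+g-1)\chi.$$
It remains to divide $\psi$ by two. We treat the two genera separately.
\begin{enumerate}
\item The case $g=0$. By admissibility, $H^2(-D)$ has degree zero on every component of every fiber. So it is the pull-back of a line bundle $\Lambda$ on $\CM$. Restriction to $p_i$ gives $\psi_i=\Lambda-2p_i^*H$, and therefore
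$$\psi=2\Big(d\Lambda-\sum_ip_i^*H\Big).$$
\item The case $g=1$. Let $\Delta_I$ be the divisor where $C$ has a rational tail carrying the points $p_i$, $i\in I$. The map $\pi^*\lambda\to\omega_\pi$ vanishes exactly along the rational tails, to first order. So $\psi_i=\lambda+\sum_{I\ni i}\Delta_I$. By admissibility $\Delta_I$ is empty unless $|I|$ is even, and therefore
$$\psi=2\Big(d\lambda+\sum_I\frac{|I|}{2}\Delta_I\Big).$$
\end{enumerate}
Both identities are tensor products over $i$ of natural isomorphisms, so they are equivariant.
\end{proof}

\begin{remark}
A disc whose double has degree $e$ has Maslov index $\mu=4e$. If it is a bubble with $m$ boundary marked points, the condition for cancellation in \cite{C} is $\mu+2(m+1)\equiv2$ mod $4$, which says that $m$ is even. This is the parity used above.
\end{remark}

\subsection{The index of a curve}
The Jacobian $J=\det(d\,ev)$ is an $S_n$-invariant section of $\omega_{ev}$. Consider a point of $[\CM/S_n]$ with values in a field $L$, at which $J\neq0$. Using (\ref{eq:or}), write $J=u\,e^2$, where $e$ is a basis of the fiber of $\Theta$. We call $\la u\ra\in GW(L)$ the \emph{index} of the curve.

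For $g=0$ we can make it explicit. Let $\CR\subset\mathbb A_\ZZ^{4d+4}$ be the space of quadruples $f=(f_0,\dots,f_3)$ of binary forms of degree $d$ without a common zero. We write them as polynomials in $t$. For polynomials $h_0,\dots,h_3$ of degree at most $d-2$, consider
\begin{equation}\label{eq:theta}
(h_0,\dots,h_3)\mapsto\Big(\sum_i h_if_i,\ \ \sum_i h_if_i' \bmod t^{2d-3}\Big).
\end{equation}
The source has rank $4d-4$, and the target has rank $(2d-1)+(2d-3)=4d-4$. We define $\theta(f)$ to be the determinant of this map in the monomial bases.

In the next lemma the marked points are allowed to coincide.

\begin{lemma}\label{lem:jac}
On $\CR\times(\PP^1)^n$, the Jacobian of the evaluation map modulo scaling and reparametrization has the divisor
$$\dv\theta+2\sum_{i<l}\{p_i=p_l\}.$$
\end{lemma}
\begin{proof}
The Jacobian is not identically zero, by Lemma \ref{lem:mod}(4). Let $N$ be the complex $[T_{\PP^1}\to f^*T]$ in degrees $-1$ and $0$, which has rank two. The cone of $d\,ev$ is the cone of the composition
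$$R\pi_*N\to R\pi_*(N|_D)\to\bigoplus_i p_i^*N.$$
For a vector bundle of rank $r$ in place of $N$, the determinant of the second map is the $r$-th power of the Vandermonde determinant, up to a unit. So the second map contributes $2\sum\{p_i=p_l\}$.

The first map contributes the divisor of $R\pi_*N(-D)$. Locally on the base $\CO(-D)\cong\CO(-2d)$, so this complex is Serre dual to $R\pi_*N^\vee(2d-2)$. Let $\mathcal J$ be the bundle of $1$-jets of $\CO(d)$. By the Euler sequence, $N^\vee(d)$ is quasi-isomorphic to the map $\CO^4\to\mathcal J$ given by the jets of the $f_i$. After twisting by $\CO(d-2)$, neither term has higher cohomology. So the divisor is that of the determinant of
$$H^0(\CO(d-2))^4\to H^0(\mathcal J(d-2)).$$
The target consists of the pairs of polynomials $(a,b)$ with $\deg a\leq2d-2$ and $\deg(d\cdot a-tb)\leq2d-3$. Such a pair is determined by $a$ and by $b\bmod t^{2d-3}$, and these are arbitrary. Hence the map is (\ref{eq:theta}).
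\end{proof}

There are two evident changes that we can make in (\ref{eq:or}). We can multiply the isomorphism by $-1$, and we can replace $\Theta$ by $\Theta\otimes\sigma$.

\begin{prop}\label{prop:index}
For $g=0$ these choices can be made so that the index of every curve with domain $\PP^1_L$ is $\la\theta(f)\ra$.
\end{prop}
\begin{proof}
Let $\mathcal D\subset\mathbb A^{n+1}_\ZZ$ be the space of binary forms of degree $n$ with invertible discriminant. There is a natural map $\CR\times\mathcal D\to[\CM/S_n]$. Its source is open in an affine space over $\ZZ$, so the pull-back of $\Theta$ is trivial. The complement of $\CR$ has codimension three and the discriminant is irreducible, so the units on $\CR\times\mathcal D$ are $\pm\mathrm{disc}^m$. By Lemma \ref{lem:jac}, we have $J=\pm\mathrm{disc}^m\theta$ in a basis of $\Theta$. The pull-back of $\sigma$ is $\det\pi_*\CO_D$, and it has a basis whose square is $\pm\mathrm{disc}$. Hence we can make $m$ even and the sign positive.
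\end{proof}

We fix this choice for $g=0$, and any choice for $g=1$. If $g=0$ and $d$ is odd, a smooth domain over $L$ has a line bundle of odd degree, so it is always $\PP^1_L$.

\subsection{Comparison of a curve and its translates}\label{sec:transl}
By (\ref{eq:or}), an element $\gamma\in GL_4(k)$ multiplies the isomorphism $\Theta^2\cong\omega_{ev}$ by a power of $\det\gamma$. Up to squares, the factor is as follows.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & $d$ odd & $d$ even\\ \hline
$g=0$ & $1$ & $\det\gamma$\\ \hline
$g=1$ & $\det\gamma$ & $1$\\ \hline
\end{tabular}
\end{center}
Where the entry is $\det\gamma$, we will see that the count vanishes in $W(k)$. Over $\RR$ this is the familiar vanishing by a reflection, which was observed by Mikhalkin in genus zero.

\section{Reducible curves and their images}\label{sec:red}
Let $\partial\CM$ be the complement of $\CM$ in its closure in $\CK$. We need to take the closure because $\CK$ has other components when $g=1$. Let $Z\subset P$ be the closed set of configurations in which some three of the points lie on a line. It has codimension two in every characteristic, and it contains all configurations with two equal points. By the \emph{core} of a curve of genus one we mean its smallest subcurve of arithmetic genus one.

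\begin{prop}\label{prop:codim}
The set $ev(\partial\CM)$ has codimension at least two in each geometric fiber of $P\to\Spec\ZZ$.
\end{prop}
\begin{proof}
We may ignore the stable maps which lie over $Z$.

Suppose first that $g=0$, or that the core is not contracted. By Lemma \ref{lem:mod}(1), such maps with at least two nodes form a family of dimension at most $3n-2$. An irreducible domain is admissible. So we may assume that $C$ consists of two smooth components which meet at one point. Let $e_i$ be their degrees and $n_i$ their numbers of marked points. A contracted component would be rational and would carry two marked points, so $e_i>0$.

The $i$-th component, with its marked points, moves in a family of dimension $4e_i+n_i$. Suppose that the image of the stratum has codimension at most one. Then so does its projection to $(\PP^3)^{n_i}$, and we obtain the inequality of \cite{C},
$$4e_i+n_i\geq3n_i-1\qquad(i=1,2).$$
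Hence $n_i\leq2e_i$. Since $n_1+n_2=2(e_1+e_2)$, both are equalities and the map is admissible.

Now suppose that $g=1$ and the core is contracted. Let $C_0$ be the largest connected contracted subcurve which contains the core. The rest of $C$ consists of $m\geq1$ trees $C_1,\dots,C_m$ of rational curves. The tree $C_l$ is attached to $C_0$ at a point $q_l$ of a non-contracted component. We use the following lemma, which is proved in section \ref{sec:mod}.

\begin{lemma}\label{lem:dep}
If the stable map lies in the closure of $\CM$, and $v_l$ is a non-zero tangent vector of $C_l$ at $q_l$, then $df(v_1),\dots,df(v_m)$ are linearly dependent.
\end{lemma}

The configuration is determined by the genus zero stable maps $f|_{C_l}$, with $q_l$ as an additional marked point. Such tuples of maps form a space of dimension at most $4d+n+m=3n+m$. The bundle $H(-2q_l)$ has degree at least $-1$ on one component of $C_l$ and non-negative degree on the others. So $H^1(C_l,f^*T(-2q_l))=0$, and evaluation of the $1$-jets at the $q_l$ is a smooth map. The condition $f(q_1)=\dots=f(q_m)$ has codimension $3(m-1)$, and linear dependence has codimension $\max(4-m,0)$. The dimension of the image is therefore at most
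$$3n+m-3(m-1)-\max(4-m,0)\leq3n-1-m\leq3n-2.\qedhere$$
\end{proof}

The stack $\CK$ is proper over $\ZZ$ by \cite{AO}. So $U'=P\setminus(Z\cup ev(\partial\CM))$ is open, and $\CM$ is proper over $U'$. We define $U\subset U'$ to be the open set over which the fibers of $\CM$ are finite, and $M\subset\CM$ to be the preimage of $U$. Both are invariant under $S_n\times GL_4$.

\begin{prop}\label{prop:finite}
The complement of $U$ has codimension at least two in each geometric fiber of $P$, and $ev:M\to U$ is a finite flat map of schemes.
\end{prop}
\begin{proof}
The image of $\CM$ in $U'$ is closed, and it contains the generic point by Lemma \ref{lem:mod}(4). So it is all of $U'$. Each geometric fiber of $\CM$ over $\ZZ$ is irreducible of dimension $3n$. Thus, in each characteristic, the preimage of $U'\setminus U$ has dimension at most $3n-1$, and $U'\setminus U$ has dimension at most $3n-2$. With Proposition \ref{prop:codim} this gives the first statement.

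By Lemma \ref{lem:mod}(3), $M$ is an algebraic space. It is proper and quasi-finite over $U$, hence a finite $U$-scheme. It is flat because $M$ and $U$ are smooth over $\ZZ$ of the same dimension.
\end{proof}

In each characteristic the smooth embedded curves are dense in $M$. So for a general configuration, the fiber of $M$ consists of such curves.

\section{Invariance of the count}\label{sec:inv}
Duality for the finite flat map $ev$ identifies $ev_*\omega_{ev}$ with the dual of $ev_*\CO_M$, in such a way that $J$ corresponds to the trace. Hence the pairing
\begin{equation}\label{eq:form}
ev_*\Theta\otimes ev_*\Theta\to ev_*\omega_{ev}\to\CO_U
\end{equation}
is a unimodular $S_n$-equivariant symmetric bilinear form on the vector bundle $ev_*\Theta$. This description of the degree of an oriented finite map is standard (cf.\ \cite{KLSW}).

Let $R$ be a ring, $A$ an \'etale $R$-algebra of degree $n$, and $\bx\in\PP^3(A)$. The algebra $A$ corresponds to an $S_n$-torsor over $\Spec R$, and $\bx$ corresponds to an equivariant map from this torsor to $P$. We say that $\bx$ is \emph{in $U$} if this map takes values in $U$. In that case we pull back (\ref{eq:form}) and descend it to $R$. We denote the resulting unimodular form by $N_{g,d}(\bx)$. Its formation commutes with any change of rings.

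When $R=k$ is a field, the form is an orthogonal sum over the closed points $C$ of the scheme of curves through $\bx$. If this scheme is \'etale, then
\begin{equation}\label{eq:local}
N_{g,d}(\bx)=\sum_C\Tr_{k(C)/k}\big(\mathrm{index}(C)\big).
\end{equation}
Indeed, if $J=ue^2$, then the pairing of $ae$ and $be$ is $\Tr(ab/u)$.

\begin{theorem}\label{thm:inv}
For any field $k$, the class of $N_{g,d}(\bx)$ in $GW(k)$ depends only on the type of $\bx$. It is a multiple of $\la1,-1\ra$ if $d+g$ is even.
\end{theorem}
\begin{proof}
The rank is constant, so we work in $W(k)$. Since $W(k)\to W(k(t))$ is injective, we may assume that $k$ is infinite.

Let $\bx_0,\bx_1$ be configurations of type $A$ in $U$. Choose a plane over $k$ which contains none of their points. The configurations of type $A$ which avoid this plane form the affine space $A\oplus A\oplus A$ of dimension $3n$ over $k$. Those which are not in $U$ form a closed subset of dimension at most $3n-2$, by Proposition \ref{prop:finite}. The cones over this subset with vertices $\bx_0$ and $\bx_1$ have dimension at most $3n-1$. Choose a $k$-point $\bx_2$ outside their closures.

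For $i=0,1$, the line $(1-t)\bx_i+t\bx_2$ is a configuration in $U$ over $k[t]$. It gives a unimodular form over $k[t]$. By Harder's theorem, in any characteristic such a form is the orthogonal sum of a form extended from $k$ and a metabolic form (\cite{La}, Chapter VII, \S3). So its values at $t=0$ and $t=1$ are Witt equivalent. Hence
$$N_{g,d}(\bx_0)=N_{g,d}(\bx_2)=N_{g,d}(\bx_1).$$

Now let $d+g$ be even, and let $q$ be the anisotropic part of $N_{g,d}(\bx)$. Take $\gamma\in GL_4(k(t))$ with determinant $t$. By section \ref{sec:transl}, $N_{g,d}(\gamma\bx)=\la t\ra N_{g,d}(\bx)$. So $q\perp\la-t\ra q$ vanishes in $W(k(t))$. But comparison of leading terms shows that this form is anisotropic. Hence $q=0$.
\end{proof}

\section{The case of conjugate points}\label{sec:conj}
We now study how the count depends on $A$. Over an infinite field $k$, every type is represented by a configuration in $U$, and we write $N_{g,d}(A)\in W(k)$ for the count.

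Let $k_0$ be a field of characteristic different from two. A \emph{Witt invariant} over $k_0$ assigns an element of $W(k)$ to each \'etale algebra of degree $n$ over each extension $k$ of $k_0$, compatibly with field extensions. We use the following theorem of Serre, in the form given in \cite{BRW}. Here $e_j$ is the $j$-th elementary symmetric polynomial.

\begin{theorem}[\cite{GMS} \S29, \cite{BRW} \S2]\label{thm:serre}
The Witt invariants over $k_0$ form a free $W(k_0)$-module. It has a basis $\beta_0,\dots,\beta_d$ characterized by
$$\beta_j\Big(\prod_{i=1}^dk[x]/(x^2-a_i)\Big)=e_j\big(\la2,2a_1\ra,\dots,\la2,2a_d\ra\big).$$
\end{theorem}

It is convenient to use the basis $\alpha_0,\dots,\alpha_d$ whose values on the same algebras are
\begin{equation}\label{eq:alpha}
\alpha_j=e_j\big(\la2\ra-\la2a_1\ra,\dots,\la2\ra-\la2a_d\ra\big).
\end{equation}
Since $\la2\ra-\la2a\ra=2-\la2,2a\ra$, the two bases are related by a triangular integer matrix with diagonal entries $\pm1$. Put $a_I=\prod_{i\in I}a_i$. If the $a_i$ are independent variables, then the classes $\la a_I\ra$ are linearly independent over $W(k_0)$, by Springer's theorem on fields of Laurent series. In that case the values (\ref{eq:alpha}) are also linearly independent.

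The proof of the next proposition follows the treatment of ramification in \cite{BRW}.

\begin{prop}\label{prop:odd}
There are $c_j\in\ZZ$ and $\epsilon_j\in\{0,1\}$, with $\epsilon_0=0$, such that
\begin{equation}\label{eq:gamma}
N_{g,d}(\bx)=\sum_{j=0}^d\gamma_j\,\alpha_j(A),\qquad \gamma_j=c_j+\epsilon_j(\la2\ra-1),
\end{equation}
in $W(k)$, for every configuration in $U$ over a field of characteristic different from two.
\end{prop}
\begin{proof}
By Theorem \ref{thm:inv}, $N_{g,d}$ is a Witt invariant over $\QQ$. So in characteristic zero it equals $\sum\gamma_j\alpha_j$ with $\gamma_j\in W(\QQ)$. Recall the exact sequence (\cite{MH}, Chapter IV, \S2)
$$0\to\ZZ\to W(\QQ)\xrightarrow{(\partial_p)}\bigoplus_pW(\FF_p)\to0,$$
in which $\partial_2$ is the parity of the $2$-adic valuation of the determinant.

Let $p$ be odd. Consider the discrete valuation ring $R=\ZZ[t,a_1,\dots,a_d]_{(p)}$ and the algebra $A=\prod R[x]/(x^2-a_i)$, with reduction $\overline A$. The residue field is infinite, so there is a configuration of type $\overline A$ in $U$. It lifts to a configuration in $U$ over $R$. Thus the count over the fraction field comes from a unimodular form over $R$, and its residue $\sum\partial_p(\gamma_j)\alpha_j(\overline A)$ vanishes. By linear independence, $\partial_p\gamma_j=0$. As this holds for all odd $p$, the $\gamma_j$ have the stated form.

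Reducing the same unimodular form modulo $p$ gives (\ref{eq:gamma}) for $\overline A$. Theorem \ref{thm:serre} with $k_0=\FF_p(t)$, together with linear independence, then gives (\ref{eq:gamma}) over all extensions of $\FF_p(t)$. For an arbitrary field $k$ of characteristic $p$, we pass to $k(t)$.

Finally, take $R=\ZZ[t]_{(2)}$ and $A=R^n$. The count over the fraction field is $\gamma_0$, and it comes from a unimodular form over $R$. So $\partial_2\gamma_0=0$, that is, $\epsilon_0=0$.
\end{proof}

Define integers $b_j$ by $\sum c_j\alpha_j=\sum b_j\beta_j$. The signature of $\beta_j(\CC^s\times\RR^{n-2s})$ is $2^j\binom{d-s}{j}$, so the $b_j$ solve the triangular system in part (3) of the main theorem. The terms with $\epsilon_j$ disappear if $2$ is a square or if $A=k^n$. They also disappear over a finite field, because $\alpha_j(A)$ has even rank for $j\geq1$, and there the product of two classes of even rank is zero. This proves (3) for $g=1$.

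\section{The case of rational curves}\label{sec:two}
In this section we complete the proof of (3).

\begin{theorem}\label{thm:two}
If $g=0$, then $\epsilon_j=0$ for all $j$.
\end{theorem}

For even $d$ this follows from Theorem \ref{thm:inv}. So we assume that $d$ is odd, and we fix $1\leq j\leq d$. The coefficient $\gamma_j$ can be read off when $j$ pairs of conjugate points collide. To control the limit curves in characteristic two, we put all the points on an elliptic quartic. This specialization is due to Koll\'ar \cite{Ko}, and it is also the basis of \cite{BG}.

\subsection{Points on an elliptic quartic}
An elliptic quartic $E\subset\PP^3$ is the base locus of a pencil of quadrics. We call a set of points of $E$ \emph{independent} if these points and the hyperplane class are linearly independent over $\ZZ$ in $\Pic E$.

\begin{lemma}\label{lem:quadric}
Let $x_1,\dots,x_n$ be points of $E$ over an algebraically closed field. Suppose that no point occurs more than twice, and that the distinct points are independent. Let $Q$ be a quadric of the pencil, and let $\Gamma$ be an effective divisor on $Q$, not containing $E$, with $\Gamma\cdot E=\sum x_i$. Then $Q$ is smooth, and $\Gamma$ is reduced and irreducible.
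\end{lemma}
\begin{proof}
As $E$ spans $\PP^3$, the quadric $Q$ is smooth or a cone over a smooth conic. As $E$ is a smooth Cartier divisor on $Q$, it avoids the vertex. The divisor classes of $Q$ restrict to a subgroup of $\Pic E$, of rank at most two if $Q$ is smooth and at most one otherwise. This subgroup contains the hyperplane class and $\sum x_i$. By independence, $Q$ is smooth, and a component of $\Gamma$ of degree $e$ cuts out the divisor $\frac ed\sum x_i$. Its coefficients are integers, so $e=d$ or $e=d/2$. The second case is impossible since $d$ is odd.
\end{proof}

Let $\kappa$ be an uncountable algebraically closed field of characteristic two, $\CO$ its ring of Witt vectors, and $K=\CO[1/2]$. Let $E\subset\PP^3_\CO$ be a smooth elliptic quartic, with equations $q_0=q_1=0$. Choose $y_1,\dots,y_n\in E(\CO)$ such that $y_{2i-1}=y_{2i}$ for $i\leq j$, and such that their reductions form an independent set of $n-j$ points. The completed local ring of $E^n$ at the reduction of $(y_l)$ is
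$$B=\CO[[z_1,\dots,z_n]].$$
Here $z_l$ vanishes at $y_l$, and for $i\leq j$ we take $z_{2i-1}$ and $z_{2i}$ from the same coordinate on $E$. The group $G=(\ZZ/2)^j$ acts by exchanging the members of these pairs. Let $F$ be the fraction field of $B$, and let $\xi\in E^n(F)$ be the tautological point.

Let $\CN$ be the space of tuples $(\PP^1,p_1,\dots,p_n,f)$ over $\CO$, up to isomorphism, where $f$ has degree $d$ and is birational onto its image. The only coincidences that we allow are $p_{2i-1}=p_{2i}$ for $i\leq j$. This is a smooth algebraic space of relative dimension $3n$. It is open in $\CK_\CO$, a coincidence being represented by a contracted tail with two marked points.

Let $Y\subset\CN$ be the closed subspace where $f^*q_0$ and $f^*q_1$ vanish on the subscheme $D$. On $Y$ these are sections of the fiberwise trivial bundle $H^2(-D)$. They do not both vanish on a fiber, since $\PP^1$ cannot dominate $E$. So they define a map from $Y$ to the pencil, such that $f$ takes values in the corresponding quadric and $f^{-1}(E)=D$.

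\begin{lemma}\label{lem:Y}
The space $Y\times_{E^n}\Spec B$ is the spectrum of a finite flat $B$-algebra $S$, whose local rings are complete intersections. The point $\xi$ lies in $U$. The fiber of $M$ over $\xi$ is $\Spec(S\otimes_BF)$, and it is \'etale.
\end{lemma}
\begin{proof}
\emph{Properness.} Consider a stable map over the closed point of $B$ which lies in the closure of $Y$ in $\CK_\CO$. Its image lies on a quadric of the pencil. No component of the image is $E$, so by specialization $f_*[C]\cdot E=\sum f(p_l)$. By Lemma \ref{lem:quadric}, exactly one component is not contracted, and $f$ is birational on it. Each tree attached to this component carries at least two marked points with the same image, so it carries exactly one of the $j$ pairs. Thus the map lies in $\CN$, and hence in $Y$. It follows that $Y\times_{E^n}\Spec B$ is proper over $B$.

\emph{Finiteness and flatness.} Let $X$ be a complete connected smooth curve which maps to the closed fiber. Three marked points with different images trivialize the family of domains over $X$. Every other marked point avoids one of these three, so it is constant. The map $\PP^1\times X\to\PP^3$ contracts $\{p_1\}\times X$, so by the rigidity lemma it factors through $\PP^1$. Hence $X$ is contracted, and we obtain a finite $B$-algebra $S$. Since $Y$ is cut out of $\CN$ by $2n$ equations, the local rings of $S$ are complete intersections of dimension $n+1$. Therefore $S$ is flat over the regular ring $B$.

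\emph{The generic fiber.} Take any genus zero stable map of degree $d$ through $\xi$, over $\overline F$. The image of a component of degree $e>0$ meets $E$ in at most $2e$ points. As there are $2d$ points $\xi_l$, it contains exactly $2e$ of them and no other point of $E$, and different components contain different $\xi_l$. By B\'ezout's theorem, the quadric of the pencil through one more point of this image contains the whole image. The images of two components can meet only outside $E$, and then they lie on the same quadric. So $f(C)$ lies on one quadric $Q$, and $f_*[C]\cdot E=\sum\xi_l$.

The points $\xi_l$ are generic on $E$, hence distinct and independent. By Lemma \ref{lem:quadric}, $Q$ is smooth, $C$ is irreducible, and the map belongs to $Y$. In particular there are finitely many such maps, and all are admissible. No three points of $E$ are collinear, so $\xi\in U$. Where the marked points are distinct, $Y$ is the scheme-theoretic preimage of $E^n$. So the fibers of $Y$ and $M$ over $\xi$ agree.

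Near these points, $Y$ parametrizes a smooth quadric $Q$ of the pencil, a map $f:\PP^1\to Q$ transverse to $E$, and an ordering of $f^{-1}(E)$. This space is smooth because $H^1(f^*T_Q)=0$. As $F$ has characteristic zero, the generic fiber is \'etale.
\end{proof}

Forgetting the order within each pair maps $Y$ to a space $Y'$ on which we have divisors $D_i=p_{2i-1}+p_{2i}$ of degree two. Let $S'$ be the product of the completed local rings of $Y'$ at the images of the closed points of $\Spec S$. Over $S'$ we choose a coordinate $t$ on the domain in which all marked points are finite, and four polynomials representing $f$. Then $\theta=\theta(f)$ lies in $S'$.

Let $t_l\in S$ be the coordinate of $p_l$. The ring $S$ is obtained from $S'$ by adjoining a root of the monic equation of each $D_i$. So it is a free $S'$-module with the basis
$$t_I=\prod_{i\in I}t_{2i-1},\qquad I\subset[j]=\{1,\dots,j\}.$$
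We put $\eta_i=t_{2i-1}-t_{2i}$ and $\eta=\eta_1\cdots\eta_j$. The pull-back of the coordinate of $E$ to $D_i$ has the form $\rho_i+\varphi_it$ with $\rho_i,\varphi_i\in S'$. Thus
\begin{equation}\label{eq:z}
z_{2i-1}=\rho_i+\varphi_it_{2i-1},\qquad z_{2i}=\rho_i+\varphi_it_{2i}\qquad(i\leq j),
\end{equation}
and $z_l\in S'$ for $l>2j$.

\begin{lemma}\label{lem:tau}
The formula $\tau(s)=\Tr_{S\otimes F/F}(s/\theta)$ defines a $G$-equivariant map $S\to B$ which generates the $S$-module $\Hom_B(S,B)$.
\end{lemma}
\begin{proof}
Extend the coordinate on $E$ near each $y_l$ to coordinates $(z,u,v)$ on $\PP^3$ with $E=\{u=v=0\}$, using the same ones for both members of a pair. Then $ev$ has components $z_l,u_l,v_l$ on $\CN$. For $i\leq j$, write $u_{2i-1}-u_{2i}=\eta_iu_i'$ and $v_{2i-1}-v_{2i}=\eta_iv_i'$. The equations of $Y$ are $u_{2i},u_i',v_{2i},v_i'$ for $i\leq j$, and $u_l,v_l$ for $l>2j$.

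Let $\mathfrak d$ be the Jacobian of these $2n$ functions together with $z_1,\dots,z_n$. On $Y$ we have $d(\eta_iu_i')=\eta_i\,du_i'$, and similarly for $v$. So $J=\pm\eta^2\mathfrak d$ in $S$. By Lemma \ref{lem:jac}, $J$ is also a unit times $\eta^2\theta$. The element $\eta_i$ divides $z_{2i-1}-z_{2i}$, so by flatness it is not a zero divisor. Hence $\mathfrak d$ is a unit times $\theta$.

By Tate's theorem on finite flat complete intersections (\cite{MR}, Appendix), $\Hom_B(S,B)$ is free of rank one over $S$, and the trace is $\mathfrak d$ times a generator. So $\tau$ is a generator. It is equivariant because $\theta\in S'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
Let $S_0=S/(z_1,\dots,z_n)$, and let $\tau_0:S_0\to\CO$ be the reduction of $\tau$. The form $\tau_0(ss')$ on $S_0$ is unimodular and $G$-invariant. For $I\subset[j]$, let $V_I\subset S_0[1/2]$ be the subspace on which the $i$-th generator of $G$ acts by $-1$ for $i\in I$ and by $1$ otherwise. These subspaces give an orthogonal decomposition over $K$.

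\emph{Step 1. We have $V_{[j]}=(-1)^j\la2^j\ra\gamma_j$ in $W(K)$.}

Put $\delta_i=z_{2i-1}-z_{2i}$ and $a_i=\delta_i^2$. The point $\xi$ descends to a configuration over $F^G$ of type
$$A=\prod_{i\leq j}F^G(\sqrt{a_i})\times(F^G)^{n-2j}.$$
By (\ref{eq:local}) and Proposition \ref{prop:index}, $N_{0,d}(A)$ is the form $\tau(ss')$ on $(S\otimes_BF)^G$.

Extend scalars from $B$ to $K[[z_1,\dots,z_n]]$. The ring of invariants is a power series ring over $K$ in $a_1,\dots,a_j$ and $n-j$ other variables. Choose an orthogonal basis of each $V_I$, lift its vectors to eigenvectors of $G$, and apply the Gram--Schmidt process. This process preserves eigenvectors. If $e$ is the resulting lift of a basis vector $\overline e$ of $V_I$, then $e\prod_{i\in I}\delta_i$ is invariant. Its norm is $a_I\tau_0(\overline e^{\,2})$ times an invariant power series with constant term $1$, and such a series is a square. Hence, over the fraction field of the ring of invariants,
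$$N_{0,d}(A)=\sum_I\la a_I\ra V_I.$$
The classes $\la a_I\ra$ are again independent over $W(K)$ by Springer's theorem. In (\ref{eq:gamma}), with $a_i=1$ for $i>j$, the coefficient of $\la a_1\cdots a_j\ra$ is $(-1)^j\la2^j\ra\gamma_j$. This proves Step 1.

\emph{Step 2. The form $V_{[j]}$ is $2^j$ times a unimodular form over $\CO$.}

Let $\mathfrak a\subset S'$ be the ideal generated by the $n$ elements $\rho_i,\varphi_i$ $(i\leq j)$ and $z_l$ $(l>2j)$, and let $\Omega=S'/\mathfrak a$. The eigenspaces of $S[1/2]$ are the free $S'[1/2]$-modules generated by the products $\prod_{i\in I}\eta_i$. By (\ref{eq:z}), the ideal $(z_1,\dots,z_n)$ of $S[1/2]$ is generated by the eigenvectors
$$\eta_i\varphi_i,\qquad 2\rho_i+\varphi_i(t_{2i-1}+t_{2i}),\qquad z_l\quad(l>2j).$$
So multiplication by $\eta$ identifies $\Omega[1/2]$ with $V_{[j]}$, and the form becomes $(a,b)\mapsto\tau_0(\eta^2ab)$.

The local rings of $S$ are Cohen--Macaulay of dimension $n+1$, and $S/(\mathfrak a,2)$ has finite length. So in each local ring where $\mathfrak a$ is a proper ideal, its $n$ generators followed by $2$ form a regular sequence. In particular,
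$$S/\mathfrak aS=\bigoplus_I\Omega\,t_I$$
is free over $\CO$, and so is $\Omega$. The matrix which expresses $z_1,\dots,z_n$ through the generators of $\mathfrak a$ has determinant $\pm\eta$, by (\ref{eq:z}). For two such regular sequences, this determinant generates the annihilator of $\mathfrak a$ in $S_0$ (\cite{BH}, \S2.3). In a local ring where $\mathfrak a$ is the unit ideal, the same holds because both are zero.

Since $\tau_0$ generates the dual of $S_0$, it follows that $\mu(s)=\tau_0(\eta s)$ generates the dual of $S/\mathfrak aS$. In other words, the form $\mu(ss')$ on $S/\mathfrak aS$ is unimodular.

Each generator of $G$ changes the sign of $\mu$. For $I\neq[j]$, the summand $\Omega\,t_I$ is fixed by one of the generators, so $\mu$ vanishes on it. Define $\mu'(a)=\mu(a\,t_{[j]})$ for $a\in\Omega$. If $a\in\Omega/2\Omega$ lies in the kernel of the form $\mu'(ab)$, then $\mu(as)\equiv0$ mod $2$ for all $s$, and so $a=0$. Thus $\mu'(ab)$ is unimodular. Finally, $\eta$ is the alternating sum of the $2^j$ translates of $t_{[j]}$ under $G$. Therefore
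$$\tau_0(\eta^2ab)=\mu(\eta ab)=2^j\mu'(ab),$$
which proves Step 2.

By the two steps, $\gamma_j$ is Witt equivalent over $K$ to a unimodular form. So its determinant has even valuation. Since $2$ is a uniformizer of $\CO$, this says that $\epsilon_j=0$. \qed

\begin{remark}\label{rem:vanish}
A closed point of $\Spec\Omega$ gives an irreducible curve of degree $d$ on a smooth quadric with $j$ singular points. Its arithmetic genus is at most $(d-1)(d-3)/4$. Hence $c_j=0$, and so $b_j=0$, for all $j>(d-1)(d-3)/4$.
\end{remark}

\section{Remarks on the moduli spaces}\label{sec:mod}
We collect here the facts about stable maps which were used above.

\begin{lemma}\label{lem:mod}
\begin{enumerate}
\item Consider stable maps to $\PP^3$ of degree $e$ with $m$ marked points, which have genus zero, or have genus one and do not contract the core. They form a smooth stack over $\ZZ$ of relative dimension $4e+m$. In each characteristic, the maps with $r$ nodes have codimension $r$.
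\item The map $\CM\to\overline{\CM}_{g,n}$ is smooth, and the geometric fibers of $\CM$ over $\ZZ$ are irreducible.
\item An admissible map which does not lie over $Z$ has trivial automorphism group scheme.
\item The map $ev:\CM_\QQ\to P_\QQ$ is dominant.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $H$ has non-negative degree on each component. So $H^1(C,H)$ vanishes in genus zero, and in genus one it equals $H^1$ of the restriction to the core. The core has trivial dualizing sheaf, so this group vanishes if the core is not contracted. By the Euler sequence, $H^1(C,f^*T)=0$. Hence the stack is smooth over the stack of prestable pointed curves, of relative dimension $4e+3(1-g)$. This gives (1).

The pointed domain of an admissible map is stable, so the same argument gives the smoothness in (2). The maps with smooth domain are dense in each geometric fiber. They form an open set in a projective bundle over the universal Picard variety of degree $d$ over $\CM_{g,n}$, which is irreducible.

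For (3), the automorphism group scheme is reduced because the pointed domain is stable. An automorphism preserves each component, since each has marked points. It is the identity on a component of geometric genus zero. A smooth elliptic component has degree at least two. If the degree is two, its four marked points map to a line. Otherwise it has at least six marked points, and a non-trivial automorphism of an elliptic curve has at most four fixed points.

Part (4) says that in characteristic zero, for $g\leq1$ and $d\geq g+3$, a smooth curve of genus $g$ and degree $d$ passes through $2d$ general points of $\PP^3$. This is a special case of the interpolation theorem of \cite{ALY}.
\end{proof}

Lemma \ref{lem:dep} is well known over $\CC$ (see Vakil \cite{V}). We give a proof because we need it in mixed characteristic.

\begin{proof}[Proof of Lemma \ref{lem:dep}]
After a field extension, the map is the special fiber of a family with smooth generic fiber over a complete discrete valuation ring $R$, with uniformizer $\varpi$ and algebraically closed residue field. We resolve the singularities of the total space, which inserts contracted chains of rational curves at the nodes.

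Let $\zeta$ generate the global sections of the relative dualizing sheaf. Its divisor is a sum $\sum m_\Gamma\Gamma$ of components of the special fiber, and $m_\Gamma=0$ on the core. Let $\Gamma$ be a component outside the core, $\Gamma'$ its neighbor towards the core, and $\Gamma_1,\dots,\Gamma_c$ its other neighbors. The degree of the dualizing sheaf on $\Gamma$ is
$$c-1=(m_{\Gamma'}-m_\Gamma)+\sum_i(m_{\Gamma_i}-m_\Gamma).$$
By induction from the ends of the trees, $m_\Gamma=m_{\Gamma'}+1$. So $m_\Gamma$ is the distance from $\Gamma$ to the core in the dual graph.

Let $r$ be the least distance of a non-contracted component, and put $\zeta'=\varpi^{-r}\zeta$. Then $\zeta'$ vanishes on the components at distance greater than $r$. A non-contracted component at distance $r$ contains one of the points $q_l$. On it, $\zeta'$ restricts to a differential $\zeta_l$ with a double pole at $q_l$ and no other pole.

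Choose a linear form $\ell_0$ over $R$ which does not vanish at the images of the nodes and of the contracted components. Let $\phi=f^*(\ell/\ell_0)$ for another linear form $\ell$. The total residue of $\phi\zeta'$ along the relative divisor $\{f^*\ell_0=0\}$ is an element of $R$. It is zero by the residue theorem on the generic fiber. We reduce modulo $\varpi$ and apply the residue theorem on each non-contracted component at distance $r$. This gives $\sum_l\operatorname{Res}_{q_l}(\phi\zeta_l)=0$, where the sum is over these components.

Each term is the derivative of $\phi$ along a non-zero tangent vector at $q_l$, which does not depend on $\ell$. The differentials of the functions $\ell/\ell_0$ span the cotangent space of $\PP^3$ at $f(C_0)$. So we obtain a non-trivial linear relation among the $df(v_l)$.
\end{proof}

\section{Spinor state and the determinant $\theta$}\label{sec:spin}
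In this section $g=0$, $d$ is odd, and we finish the proof of part (2) of the main theorem. The formula stated there follows from (\ref{eq:local}) and Proposition \ref{prop:index}.

\subsection{Spinor state of a real rational curve}
We recall the definition from \cite{W}, \S2.2. Fix an orientation and a spin structure on $\RR P^3$. A real immersion $f$ of degree $d$ is \emph{balanced} if its normal bundle $N$ is isomorphic to $\CO(2d-1)^{\oplus2}$. By the proof of Lemma \ref{lem:jac}, this is equivalent to $\theta(f)\neq0$. We call the real subbundles of degree $2d-1$ \emph{constant}.

Along $\RR P^1$, take a line field in the real normal bundle which makes one positive half turn relative to the constant ones. Together with the tangent vector and the orientation, it gives a loop of frames of $\RR P^3$. The spinor state $sp(f)=\pm1$ records whether this loop lifts to the spin structure. Adding a full turn to the line field changes the answer.

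\subsection{Comparison}
\begin{prop}
The product $sp(f)\cdot\operatorname{sign}\theta(f)$ is the same for all balanced real immersions of degree $d$.
\end{prop}
\begin{proof}
The complement of the set of immersions in $\RR^{4d+4}$ has codimension two. So the real immersions form a connected set, in which the balanced ones are dense. It suffices to prove that the product is constant on the balanced immersions near an arbitrary real immersion $f_0$.

For $f$ near $f_0$, put $N'=N(1-2d)$, and choose a real trivialization of $\det N'$ depending analytically on $f$. For large $m$, the bundle $N'(m)$ of $f_0$ has no $H^1$ and has a real section without zeros. This section extends to nearby $f$. We obtain a family of exact sequences
$$0\to\CO(-m)\to N'\to\CO(m)\to0.$$
Thus $R\Gamma(N(-2d))$ is represented by the connecting map
$$\partial:H^0(\CO(m-1))\to H^1(\CO(-m-1)),$$
and $\theta$ is $\det\partial$ times an analytic function without zeros.

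If $f$ is balanced, choose a real basis of $H^0(N')$ with determinant one. The inclusion of $\CO(-m)$ is then a pair $(u,v)$ of coprime real forms of degree $m$, and the sequence is their Koszul complex. On the space of coprime pairs, $\det\partial$ is an invertible regular function, homogeneous of degree $-2m$. So it is a constant multiple of the inverse of the resultant of $u$ and $v$.

Let $\nu$ be the degree of the map $(u:v):\RR P^1\to\RR P^1$. By the theorem of Hermite and Hurwitz (see \cite{KN}), the B\'ezout form of $u$ and $v$ has rank $m$ and signature $\nu$, and its determinant is the resultant up to a sign depending on $m$. Hence, near $f_0$,
$$\operatorname{sign}\theta(f)=\text{const}\cdot(-1)^{(m-\nu)/2}.$$

On the other hand, the line field given by $\CO(-m)$ varies continuously with $f$, and it makes $\nu$ half turns relative to the constant ones. So the line field which defines $sp(f)$ differs from it by $\pm1-\nu$ half turns, where the sign does not depend on $f$. Therefore $sp(f)$ is also a constant multiple of $(-1)^{(m-\nu)/2}$.
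\end{proof}

\subsection{Examples}
A pair of conjugate curves contributes a hyperbolic plane to the count over $\RR$. So, up to a sign depending only on $d$, the number $w_{0,d}(s)$ is the sum of the spinor states of the real curves. For $s<d$ this sum is the invariant of \cite{W}. By \cite{BG}, its values for $s=0,1,\dots,d-1$ are, up to a common sign,
\begin{align*}
d=5:&\quad 45,\ 29,\ 17,\ 9,\ 5,\\
d=7:&\quad 14589,\ 6957,\ 3093,\ 1269,\ 477,\ 173,\ 85.
\end{align*}
In both cases $b_d=0$ by Remark \ref{rem:vanish}, so these values determine all the $b_j$. Over every field $k$ of characteristic different from two, we obtain in $W(k)$
\begin{align*}
\pm N_{0,5}&=5+\beta_2,\\
\pm N_{0,7}&=85+22\beta_2+16\beta_3+9\beta_4+4\beta_5+\beta_6.
\end{align*}

\end{document}
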